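\documentclass{amsart}

\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[equation]{}

\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\TF}{\widetilde{\mathbb T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pos}[1]{[\![#1]\!]}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
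\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Crystalline deformation rings in even weight]{The Cohen--Macaulay property of crystalline deformation rings in even weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$ and let $\rbar$ be a two-dimensional mod $p$ representation of $G_{\QQ_p}$ whose deformations are unobstructed. We prove that the crystalline deformation ring of $\rbar$ is Cohen--Macaulay in every even weight. The same holds for semistable deformation rings and for unramified supercuspidal types of even determinant, and it yields integral $R=\TT$ theorems. For a given $p$, the crystalline case was known in only finitely many weights. The proof rests on a mod $p$ multiplicity one theorem for the normalizer of a nonsplit torus. The parity condition cannot be dropped: in weight $p^2$ we find an absolutely irreducible $\rbar$ whose crystalline deformation ring is not Cohen--Macaulay, and for which $R\ne\TT$.
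\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the integral structure of the potentially semistable deformation rings of Kisin~\cite{Kisin08}. Let $p\ge5$, let $\rhobar$ be a modular two-dimensional mod $p$ representation of $G_\QQ$, and let $\rbar$ be its restriction to $G_{\QQ_p}$. The ring $R$ of deformations of $\rhobar$ that are crystalline with Hodge--Tate weights $\{0,k-1\}$ maps onto a Hecke algebra $\TT$ of weight $k$. For small $k$ the Taylor--Wiles method shows that this map is bijective. For general $k$, Kisin~\cite{Kisin09} proved that it is bijective after inverting $p$. What remains is the possibility that $R$ has $p$-torsion, that is, that some crystalline deformations over Artinian rings are not accounted for by modular forms of weight $k$. This does not happen if the local deformation ring $R^\square(k)$ of $\rbar$ is Cohen--Macaulay; see Khare and Wintenberger~\cite{KW}, Snowden~\cite[\S5]{Snowden}, and Hu and Pa\v sk\=unas~\cite[\S8]{HP}.

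For $\rbar$ with scalar endomorphisms, Hu and Pa\v sk\=unas~\cite[Theorem 1.1]{HP} established the Cohen--Macaulay property in all weights for nonscalar principal series types. Their argument does not reach the crystalline, semistable or supercuspidal cases. By a second argument they showed that $R^\square(k)$ is Cohen--Macaulay for $k\le2p+1$. Recently Bao~\cite{Bao}, under mild conditions on $\rbar$, obtained the range $k<p\,k(\rbar)$, where $k(\rbar)<p^2$ is the Serre weight. In the opposite direction, $R^\square(p)$ can fail to be Cohen--Macaulay when $\rbar$ is unramified; see Sander~\cite{Sander}. For ramified $\rbar$, Bao reports computations suggesting that the property persists beyond her range in some examples, and leaves the question open.

The second argument of \cite{HP} uses a faithful Cohen--Macaulay module $M(\Theta)$ over the crystalline deformation ring, attached by Pa\v sk\=unas~\cite{Pas15} to each $\GL_2(\ZZ_p)$-stable lattice $\Theta$ in $\Sym^{k-2}$. If a certain mod $p$ multiplicity is one, then $M(\Theta)$ is free of rank one and the ring is Cohen--Macaulay. The difficulty lies in finding such a lattice, since the length of the reduction of $\Theta$ grows with $k$.

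We take for $\Theta$ the lattice generated by a power of an anisotropic quadratic form. This vector is an eigenvector for the normalizer $H$ of an unramified torus, and that is all we need to know about $\Theta$. Indeed, we prove that each character of $H$ occurs at most once in the mod $p$ representation of $\GL_2(\QQ_p)$ attached to $\rbar$. The restriction of irreducible mod $p$ representations to the torus itself was studied by Morra~\cite{Morra}, as an analogue of the theorem of Tunnell and Saito. A character of the torus can occur twice, so the passage to the normalizer is essential.

The outcome is Theorem~\ref{th:even}: \emph{if $\rbar$ is not a twist of a representation $\smat1*0\omega$, then $R^\square(k)$ is Cohen--Macaulay for every even $k$.} Here $\omega$ is the mod $p$ cyclotomic character. The theorem also covers semistable rings and unramified supercuspidal types of even determinant. The resulting isomorphism $R\cong\TT$ is Theorem~\ref{th:RT}.

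In odd weight there is no such eigenvector, and the statement itself is false. Theorem~\ref{th:odd} says that \emph{$R^\square(p^2)$ is not Cohen--Macaulay when $\rbar$ is absolutely irreducible of Serre weight $p$.} Thus Bao's bound is sharp for this $\rbar$. We do not determine all the odd weights in which the property fails, nor do we treat ramified supercuspidal types.

\section{Deformation rings and lattices}\label{se:rings}

We collect here the results of Kisin and Pa\v sk\=unas that are used below.

\begin{chunk}\label{ch:rings}
Fix a prime $p\ge5$ and a finite extension $E/\QQ_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $E$ when convenient; this does not affect our assertions. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Characters of $G_{\QQ_p}$ are viewed as characters of $\QQ_p^\times$ by class field theory. Fix a continuous representation $\rbar\colon G_{\QQ_p}\to\GL_2(\FF)$ and a lift $\psi$ of $\det\rbar$ to $\OO^\times$. All deformations have determinant $\psi$.

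A \emph{type} $\bt$ consists of an integer $k\ge2$, a two-dimensional inertial type $\tau$, and a choice between ``potentially semistable'' and ``potentially crystalline''. By \cite{Kisin08}, the framed deformation ring of $\rbar$ has a reduced $\OO$-flat quotient $R^\square(\bt)$ whose $\overline\QQ_p$-points are the lifts of the chosen kind with Hodge--Tate weights $\{0,k-1\}$ and inertial type $\tau$. It is zero or equidimensional of dimension $5$. In the potentially crystalline case $R^\square(\bt)[1/p]$ is regular.

When $\End(\rbar)=\FF$, the ring $R^\square(\bt)$ is a power series ring in three variables over a quotient $R(\bt)$ of the universal deformation ring $R_{\rbar}$. For crystalline lifts we write $R^\square(k)$ and $R(k)$.
\end{chunk}

\begin{chunk}\label{ch:even}
We call $\bt$ \emph{even} if $k$ is even, $\tau$ is a sum of two characters of inertia, and $\det\tau$, as a character of $\ZZ_p^\times$, is trivial on $-1$. The middle condition excludes only the ramified supercuspidal types. Crystalline and semistable types of even weight are even.

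If $\bt$ is even and $R^\square(\bt)\ne0$, then $\det\rbar(-1)=-1$. So if $\rbar$ is reducible, with constituents $\delta_1$ and $\delta_2$, one has
\begin{equation}\label{eq:signs}
\delta_1(-1)=-\delta_2(-1)\,.
\end{equation}
\end{chunk}

By local duality, the following condition says that $\mathrm H^2(G_{\QQ_p},\ad\rbar)=0$.

\begin{hypothesis}\label{hy:smooth}
There is no character $\delta$ with $\rbar\cong\smat\delta*0{\delta\omega}$, split or not.
\end{hypothesis}

\begin{chunk}\label{ch:modules}
Set $G=\GL_2(\QQ_p)$ and $K=\GL_2(\ZZ_p)$. Let $Z$ be the center of $G$, let $B$ be the upper triangular subgroup, and set $K_m=1+p^m\mathrm M_2(\ZZ_p)$. Let $\sigma(\tau)$ be the smooth irreducible representation of $K$ attached to $\tau$ in Henniart's appendix to \cite{BM}. For scalar $\tau$ this means a twist of the Steinberg representation of $\GL_2(\FF_p)$ in the potentially semistable case, and a character in the potentially crystalline case. The representation
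\[
\sigma(\bt)=\sigma(\tau)\otimes\Sym^{k-2}E^2
\]
of $K$ is irreducible.

Assume that $\End(\rbar)=\FF$ and $R(\bt)\ne0$. Pa\v sk\=unas attaches to $\rbar$ a smooth $\FF$-representation $\kappa(\rbar)$ of $G$ with a central character, and to each $K$-stable lattice $\Theta\subset\sigma(\bt)$ a finitely generated $R_{\rbar}$-module $M(\Theta)$. They have the following properties.
\begin{enumerate}[\quad\rm(1)]
\item $M(\Theta)$ is Cohen--Macaulay, and $R(\bt)=R_{\rbar}/\operatorname{ann}M(\Theta)$.
\item $M(\Theta)\otimes_{R_{\rbar}}\FF$ is dual to $\Hom_K(\Theta/\varpi\Theta,\kappa(\rbar))$.
\end{enumerate}
Under Hypothesis~\ref{hy:smooth} there are three possibilities for $\kappa(\rbar)$.
\begin{enumerate}[\quad\rm(a)]
\item If $\rbar$ is absolutely irreducible, then $\kappa(\rbar)$ is irreducible and supersingular.
\item If $\rbar$ has constituents $\delta_1,\delta_2$ with $\delta_1/\delta_2\ne\omega^{\pm1}$, then $\kappa(\rbar)$ has length two, with constituents $\Ind_B^G(\delta_1\otimes\delta_2\omega^{-1})$ and $\Ind_B^G(\delta_2\otimes\delta_1\omega^{-1})$.
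\item If $\rbar\cong\smat{\delta\omega}*0\delta$, then $\kappa(\rbar)$ is a twist of a representation $\beta$ with trivial central character. The layers of the socle filtration of $\beta$ are, in order, the Steinberg representation $\Sp$, the trivial representation $\one$, and $\pi_\alpha=\Ind_B^G(\omega\otimes\omega^{-1})$.
\end{enumerate}
For all this see \cite[\S\S6.1, 6.2]{Pas15} and the summary in \cite[\S\S1, 3]{HP}; statement (1) is \cite[Theorem 3.2]{HP}. In the notation of these papers, $\kappa(\rbar)$ is the Pontryagin dual of $N\mathbin{\widehat\otimes}_{R_{\rbar}}\FF$.
\end{chunk}

\begin{chunk}\label{ch:split}
Suppose instead that $\rbar=\delta_1\oplus\delta_2$ with $\delta_1/\delta_2\ne1,\omega^{\pm1}$. Let $\rbar_i$ be the nonsplit representation with semisimplification $\rbar$ and subrepresentation $\delta_i$, and let $P$ be the pseudodeformation ring of $\rbar$. By \cite{Pas17} there are an element $c$ in the maximal ideal of $P$ and functions $a_{ij}\colon G_{\QQ_p}\to P$ such that
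\[
\rho_{x,y}=\begin{pmatrix}a_{11}&xa_{12}\\ ya_{21}&a_{22}\end{pmatrix}
\quad\text{over}\quad A=P\pos{x,y}/(xy-c)
\]
is a versal deformation of $\rbar$. Moreover $\rho_{1,c}$ and $\rho_{c,1}$, over $P$, are the universal deformations of $\rbar_1$ and $\rbar_2$. The ring $P/(c)$ is the deformation ring of the character $\delta_1$, and the framed deformation ring of $\rbar$ is a power series ring in two variables over $A$.
\end{chunk}

\section{The normalizer of a torus}\label{se:torus}

\begin{chunk}\label{ch:H}
Fix a nonsquare $u\in\ZZ_p^\times$ and set
\[
t=\begin{pmatrix}0&1\\u&0\end{pmatrix},\qquad
w=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
C=\ZZ_p[t]^\times,\qquad H=C\rtimes\langle w\rangle\subset K\,.
\]
Thus $C$ is the group of units of the unramified quadratic extension of $\QQ_p$, and $w$ acts on it by Galois conjugation. Let $\sgn$ be the nontrivial character of $H/C$. The group $C$ acts transitively on $\mathbb P^1(\QQ_p)$, so
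\begin{equation}\label{eq:BH}
G=BC\quad\text{and}\quad B\cap H=\ZZ_p^\times\langle w\rangle\,.
\end{equation}
\end{chunk}

\begin{lemma}\label{le:eigenvector}
If $\bt$ is even, then $\sigma(\bt)$ contains an $H$-stable line.
\end{lemma}

\begin{proof}
Let $X,Y$ be the standard basis of $E^2$. The line in $\Sym^{k-2}E^2$ spanned by $(X^2-uY^2)^{(k-2)/2}$ is $H$-stable, so it remains to find such a line in $\sigma(\tau)$.

It is enough to find $h\in H\setminus C$ with nonzero trace on $\sigma(\tau)$. Indeed, $h$ permutes the eigenspaces of $C$, so it then preserves one of them, and an eigenvector of $h$ in that space spans an $H$-stable line.

If $\tau$ is scalar, then $\sigma(\tau)$ has odd dimension, so the involution $w$ has nonzero trace. If $\tau=\theta_1\oplus\theta_2$ for distinct characters $\theta_i$ of $\ZZ_p^\times$, then $\sigma(\tau)$ is induced from a character of the group of matrices that are upper triangular modulo some $p^m$, and this character is $\theta_1\otimes\theta_2$ on the diagonal. As $w$ has exactly two fixed points on $\mathbb P^1(\ZZ/p^m)$, its trace is $\theta_1(-1)+\theta_2(-1)=\pm2$.

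Suppose that $\tau$ is unramified supercuspidal. Choose $s\in C$ of determinant $u$ and set $h=sw$. The characteristic polynomial of $h$ is $X^2-u$, so $h$ is conjugate in $K$ to $t$. Up to a twist, $\sigma(\tau)$ is either the cuspidal representation of $\GL_2(\FF_p)$ attached to a character $\theta$ of $\FF_{p^2}^\times$, or is induced from a representation $\Lambda$ of $CK_m$ of dimension $1$ or $p$, for some $m\ge1$; see \cite[\S\S11, 19]{BuH}. In both cases $-1$ acts trivially. In the first case the trace of $t$ is $-\theta(t)-\theta(-t)=-2\theta(t)\ne0$.

In the second case, if $g\in K$ satisfies $g^{-1}tg\in CK_m$, then $g^{-1}tg\equiv\pm t\pmod{p^m}$, and so $g\in HK_m$. The trace of $t$ is therefore
\[
\tr\Lambda(t)+\tr\Lambda(-t)=2\tr\Lambda(t)\,.
\]
This is nonzero because $\Lambda(t)^2$ is a nonzero scalar and $\dim\Lambda$ is odd.
\end{proof}

\begin{chunk}\label{ch:snake}
Let $\chi\colon H\to\FF^\times$ be a smooth character and $V$ a smooth $\FF$-representation of $H$ on which $1+p\ZZ_p$ acts trivially. Write $V^\chi$ and $V_\chi$ for the largest subspace and the largest quotient of $V$ on which $H$ acts by $\chi$.

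The elements of determinant one in $C\cap K_1$ form a group $\Gamma\cong\ZZ_p$. Let $\gamma$ be a topological generator and set $\nabla=\gamma-\gamma^{-1}$. As $\gamma^2$ also generates $\Gamma$, the kernel and cokernel of $\nabla$ on $V$ are the invariants and coinvariants of $\Gamma$. The group $D$ generated by $w$ and the roots of unity in $C$ has order prime to $p$, and $H=(1+p\ZZ_p)\Gamma D$. Since $w\gamma w=\gamma^{-1}$, the map $\nabla\colon V\to V\otimes\sgn$ is $D$-equivariant.

Given an exact sequence $0\to V'\to V\to V''\to0$, apply the snake lemma to $\nabla$ and take $\chi$-isotypic parts for $D$. This gives an exact sequence
\begin{equation}\label{eq:snake}
0\to (V')^\chi\to V^\chi\to (V'')^\chi\to V'_{\chi\sgn}\to V_{\chi\sgn}\,.
\end{equation}
Note also that $\chi(-1)=1$, because $wtw=-t$.
\end{chunk}

\section{Multiplicity one and even weights}\label{se:even}

We bound $\kappa(\rbar)^\chi$ in each of the three cases of \ref{ch:modules}. For principal series, \eqref{eq:BH} and Frobenius reciprocity give
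\begin{equation}\label{eq:ps}
\dim\Ind_B^G(\eta_1\otimes\eta_2)^\chi=
\begin{cases}
1&\text{if $\chi=\eta_1\eta_2$ on $\ZZ_p^\times$ and $\chi(w)=\eta_2(-1)$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{le:supersingular}
If $\pi$ is absolutely irreducible and supersingular, then $\dim\pi^\chi\le1$.
\end{lemma}

\begin{proof}
We may assume that $\chi$ agrees with the central character of $\pi$ on $\ZZ_p^\times$. By Barthel and Livn\'e~\cite{BL} and Breuil~\cite{Breuil} there is an exact sequence
\[
0\to V\xrightarrow{\ \mathsf T\ }V\to\pi\to0\,,\qquad V=\cInd_{KZ}^G\sigma,\quad \sigma=\Sym^a\FF^2\otimes{\det}^b,
\]
where $0\le a\le p-1$ and $\mathsf T$ is the usual Hecke operator. One may replace $a$ by $p-1-a$, changing $b$, so we assume $a>0$. As $\chi(-1)=1$, the integer $a$ is even.

Write $V=\bigoplus_v\sigma_v$, where $v$ runs over the vertices of the tree of $G$. For an edge $e$ at $v$, the Iwahori subgroup of $e$ preserves a unique line $L_{v,e}$ and a unique hyperplane $N_{v,e}$ in $\sigma_v$. Since $a>0$ one has $L_{v,e}\subseteq N_{v,e}$. The lines $L_{v,e}$ are spanned by $a$th powers of pairwise independent linear forms, so any $p$ of them span $\sigma_v$. The restriction of $\mathsf T$ to $\sigma_v$ is a sum, over the edges $e=\{v,v'\}$, of maps $\sigma_v\to\sigma_{v'}$ with image $L_{v',e}$.

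Let $V(n)$ be the sum of the $\sigma_v$ with $v$ at distance $n$ from the vertex $v_0$ fixed by $K$. Write $\mathsf T=\mathsf T^++\mathsf T^-$, where $\mathsf T^\pm$ maps $V(n)$ to $V(n\pm1)$ and $V(-1)=0$. Both summands are $K$-equivariant, and by the preceding paragraph $\mathsf T^-\colon V(n+1)\to V(n)$ is surjective.

Let $n\ge1$. The group $H$ is transitive on the vertices at distance $n$. The stabilizer of $v_n=\smat{p^n}001v_0$ in $H$ acts on $\sigma_{v_n}$ through the subgroup of $\GL_2(\FF_p)$ generated by the scalars, $w$, and the upper unipotent group. The invariants and coinvariants of this unipotent group are $L_{v_n,e}$ and $\sigma_{v_n}/N_{v_n,e}$, where $e$ is the edge towards $v_0$. Since $a$ is even, $w$ acts on both by $(-1)^b$. Hence, for $\xi\in\{\chi,\chi\sgn\}$ and $n\ge1$,
\[
\dim V(n)^\xi=\dim V(n)_\xi=
\begin{cases}1&\text{if $\xi(w)=(-1)^b$,}\\0&\text{otherwise.}\end{cases}
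\]
On $V(0)$ the group $H$ acts through a group of order prime to $p$, so $V(0)_\xi\cong V(0)^\xi$, and $\mathsf T$ embeds the latter in $V(1)^\xi$. Thus $V^\xi=0=V_\xi$ when $\xi(w)\ne(-1)^b$.

Suppose $\chi(w)=(-1)^b$. Then $V_{\chi\sgn}=0$, and \eqref{eq:snake} gives
\[
\pi^\chi=V^\chi/\mathsf TV^\chi=\varinjlim_n\, V(\le n+1)^\chi/\mathsf TV(\le n)^\chi\,.
\]
Each term has dimension one because $\mathsf T$ is injective. So $\dim\pi^\chi\le1$.

Suppose $\chi(w)\ne(-1)^b$, and set $\xi=\chi\sgn$. Now $V^\chi=0$, and \eqref{eq:snake} identifies $\pi^\chi$ with the kernel of $\mathsf T$ on $V_\xi$. The image of $\mathsf T^+$ lies in the sum of the lines $L_{v,e}$ with $e$ pointing towards $v_0$. These map to zero in $V_\xi$, since $L_{v,e}\subseteq N_{v,e}$. So $\mathsf T$ acts on $V_\xi$ as $\mathsf T^-$, and it maps $V(\le n+1)_\xi$ onto $V(\le n)_\xi$. The kernel has dimension one for every $n$, and hence so does $\pi^\chi$.
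\end{proof}

\begin{lemma}\label{le:beta}
For $\beta$ as in \ref{ch:modules}(c), one has $\dim\beta^\chi\le1$.
\end{lemma}

\begin{proof}
We may assume that $\chi$ is trivial on $\ZZ_p^\times$. From \eqref{eq:snake} we get an exact sequence
\[
0\to\one^\chi\to(\Ind_B^G\one)^\chi\to\Sp^\chi\to\one_{\chi\sgn}\,.
\]
Combine this with \eqref{eq:ps}. If $\chi(w)=1$, then $\dim\one^\chi+\dim\Sp^\chi=1$ and $\pi_\alpha^\chi=0$. If $\chi(w)=-1$ and $\chi\ne\sgn$, then $\one^\chi=0=\Sp^\chi$ and $\dim\pi_\alpha^\chi=1$. This leaves $\chi=\sgn$, for which $\dim\Sp^\chi\le1$. So it suffices to show that $(\beta')^{\sgn}=0$, where $\beta'=\beta/\Sp$. The sequence
\[
0\to\one\to\beta'\to\pi_\alpha\to0
\]
does not split. Consider the connecting map
\[
\partial\colon\pi_\alpha^{K_1}\to\Hom(K_1/(1+p\ZZ_p),\FF)\,.
\]

We claim that $\partial\ne0$. Let $I_1$ be the pro-$p$ Iwahori subgroup, and set $\Pi=\smat01p0$. The image of the connecting map $\pi_\alpha^{I_1}\to\Hom(I_1,\FF)$ is stable under $\Pi$. If $\partial=0$, the elements of this image vanish on $K_1$, and hence on $\Pi K_1\Pi^{-1}$. These two groups generate $I_1$, so $(\beta')^{I_1}\to\pi_\alpha^{I_1}$ is onto. In particular $\beta'$ is generated by its $I_1$-invariants. The diagonal torus of $\GL_2(\FF_p)$ acts on $\pi_\alpha^{I_1}$ by nontrivial characters, so $\one$ is a direct summand of $(\beta')^{I_1}$ as a module over the Hecke algebra of $I_1$. By Ollivier's theorem~\cite{Ollivier}, taking $I_1$-invariants is an equivalence from representations of $G/p^{\ZZ}$ generated by such invariants to Hecke modules. So the sequence splits, and this contradiction proves the claim.

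The target of $\partial$ is the dual of $\mathfrak{sl}_2(\FF)$, which is irreducible under $K$. Thus $\partial$ is surjective, and it remains so on $C$-invariants, as $C$ acts through $\FF_{p^2}^\times$. The image of $\gamma$ spans the $C$-invariant line in $\mathfrak{sl}_2(\FF)$. Since $\pi_\alpha^C$ is a line by \eqref{eq:BH}, it follows that each nonzero $x\in\pi_\alpha^C$ is fixed by $K_1$ and satisfies $\partial(x)(\gamma)\ne0$. No lift of $x$ to $\beta'$ is then fixed by $\gamma$. Hence $(\beta')^C=\one$, and $(\beta')^{\sgn}=0$.
\end{proof}

\begin{proposition}\label{pr:free}
Assume that Hypothesis~\ref{hy:smooth} holds, $\End(\rbar)=\FF$, and $\bt$ is even with $R(\bt)\ne0$. Then there is a $K$-stable lattice $\Theta\subset\sigma(\bt)$ such that $M(\Theta)$ is free of rank one over $R(\bt)$.
\end{proposition}

\begin{proof}
Let $v$ span an $H$-stable line in $\sigma(\bt)$, as provided by Lemma~\ref{le:eigenvector}, and let $\chi$ be the reduction of its character. As $K$ is compact and $\sigma(\bt)$ is irreducible, $\Theta=\OO[K]v$ is a lattice. Evaluation at $v$ gives an injection
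\[
\Hom_K(\Theta/\varpi\Theta,\kappa(\rbar))\hookrightarrow\kappa(\rbar)^\chi\,.
\]
The target has dimension at most one. In cases (a) and (c) of \ref{ch:modules} this follows from Lemmas~\ref{le:supersingular} and \ref{le:beta}. In case (b) it follows from \eqref{eq:ps}, since by \eqref{eq:signs} the two constituents require opposite values of $\chi(w)$. By \ref{ch:modules}(2) and Nakayama's lemma $M(\Theta)$ is cyclic, and by \ref{ch:modules}(1) it is isomorphic to $R(\bt)$.
\end{proof}

\begin{theorem}\label{th:even}
Let $p\ge5$ and let $\rbar\colon G_{\QQ_p}\to\GL_2(\FF)$ satisfy Hypothesis~\ref{hy:smooth}. For every even type $\bt$ the ring $R^\square(\bt)$ is zero or Cohen--Macaulay. In particular, this holds for the crystalline and the semistable deformation rings of every even weight.
\end{theorem}

\begin{proof}
Assume $R^\square(\bt)\ne0$. If $\End(\rbar)=\FF$, apply Proposition~\ref{pr:free} and \ref{ch:modules}(1). Otherwise, by \eqref{eq:signs} and Hypothesis~\ref{hy:smooth}, we are in the situation of \ref{ch:split}. Let $A(\bt)$ be the quotient of $A$ of type $\bt$, so that $R^\square(\bt)$ is a power series ring in two variables over $A(\bt)$. Let $P_i$ be the quotient of $P$ that is the deformation ring of type $\bt$ of $\rbar_i$. By the case just treated, each $P_i$ is zero or Cohen--Macaulay of dimension two.

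The rings $P_1$ and $P_2$ have the same $\overline\QQ_p$-points $z$ with $c(z)\ne0$, because $\rho_{1,c}$ and $\rho_{c,1}$ are conjugate there. A point of $P_i$ with $c(z)=0$ gives a reducible representation whose subrepresentation lifts $\delta_i$. It is nonsplit, since $\rbar_i$ is nonsplit and $\delta_1\ne\delta_2$. In a nonsplit de Rham extension of characters of distinct weights, the subrepresentation has the larger weight. So on inertia it is $\varepsilon^{k-1}\theta$ for a constituent $\theta$ of $\tau$, and $\delta_i(-1)=-\theta(-1)$. The two constituents of $\tau$ agree on $-1$, so by \eqref{eq:signs} this can happen for at most one $i$. After renumbering, every point of $P_2$ is a point of $P_1$. Thus $P_2$ is a quotient of $P_1$.

Each element of $A$ can be written uniquely as
\[
f=\sum_{n\ge0}f_nx^n+\sum_{n\ge1}f_{-n}y^n\quad\text{with $f_n\in P$.}
\]
The ring $A(\bt)[1/p]$ is equidimensional of dimension two. The locus $x=y=0$ in it has dimension at most one, since there the lift of $\delta_1$ has one of finitely many restrictions to inertia. Hence $f$ maps to zero in $A(\bt)$ precisely when it vanishes at the points of type $\bt$ with $(x,y)\ne(0,0)$. These points form the annuli $xy=c(z)$ over the points $z$ of $P_2$, together with the punctured discs $y=0$, $x\ne0$ over the remaining points of $P_1$. So the condition is that $f_n$ maps to zero in $P_1$ for $n\ge0$, and in $P_2$ for $n<0$. That is, as a $P$-module
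\[
A(\bt)=\prod_{n\ge0}P_1x^n\times\prod_{n\ge1}P_2y^n\,.
\]

A system of parameters $s_1,s_2$ of $P_1$ is a regular sequence on each nonzero factor, and hence on $A(\bt)$. The quotient $A(\bt)/(s_1,s_2)$ has the same description, with $P_i/(s_1,s_2)$ in place of $P_i$. In this quotient $xf=0$ forces $f_n=0$ for $n\ge0$, and $yf=0$ forces $f_n=0$ for $n<0$. Its socle is therefore zero, and $\operatorname{depth}A(\bt)\ge3=\dim A(\bt)$.
\end{proof}

\section{Applications to Hecke algebras}\label{se:global}

\begin{chunk}\label{ch:global}
Let $S$ be a finite set of places of $\QQ$ containing $p$ and $\infty$. Let $\rhobar\colon G_{\QQ,S}\to\GL_2(\FF)$ be a modular representation whose restriction to $G_{\QQ(\zeta_p)}$ is absolutely irreducible. When $p=5$, assume that the projective image of this restriction is not $A_5$. Set $\rbar=\rhobar|_{G_{\QQ_p}}$. Fix a type $\bt$ and a lift $\psi\colon G_{\QQ,S}\to\OO^\times$ of $\det\rhobar$ such that $R^\square(\bt)\ne0$.

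Let $R_S(\bt)$ represent the deformations of $\rhobar$ with determinant $\psi$ whose restriction to $G_{\QQ_p}$ factors through $R^\square(\bt)$. No condition is imposed at the other primes in $S$. The following facts are known.
\begin{enumerate}[\quad\rm(1)]
\item For some $r\ge0$ there is an isomorphism of $R^\square(\bt)$-algebras
\[
R_S(\bt)\pos{z_1,z_2,z_3}\cong R^\square(\bt)\pos{x_1,\dots,x_r}/(f_0,\dots,f_r)\,.
\]
\item $R_S(\bt)$ is a finite $\OO$-algebra, and $R_S(\bt)[1/p]$ is reduced.
\item Each $\overline\QQ_p$-point of $R_S(\bt)$ arises from a newform of weight $k$.
\end{enumerate}
For (1) see \cite[\S4.1]{Kisin07}, for (2) see \cite[Theorem 1.5]{HP}, and for (3) see \cite{Kisin09,Pas15,HT}.

Let $\TT_S(\bt)$ be the $\OO$-algebra generated by the operators $T_\ell$, for $\ell\notin S$, acting on the span of the newforms in (3). It is the image of $R_S(\bt)$ in $R_S(\bt)[1/p]$.
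\end{chunk}

The first half of the next result is the known argument recalled in the Introduction.

\begin{proposition}\label{pr:flat}
If $R^\square(\bt)$ is Cohen--Macaulay, then $R_S(\bt)$ is flat over $\OO$. The converse holds when $\bt$ is potentially crystalline.
\end{proposition}

\begin{proof}
The ring $A'=R^\square(\bt)\pos{x_1,\dots,x_r}$ is equidimensional of dimension $r+5$. By \ref{ch:global}(1), one has $R_S(\bt)=A'/(\boldsymbol f)$ for a sequence $\boldsymbol f$ of length $r+4$. By \ref{ch:global}(2), the sequence $\boldsymbol f,\varpi$ is a system of parameters. If $A'$ is Cohen--Macaulay this sequence is regular, so $R_S(\bt)$ is flat.

In the potentially crystalline case $A'[1/p]$ is regular. The higher Koszul homology of $\boldsymbol f$ then vanishes after inverting $p$, and so has finite length. By Serre's formula for the multiplicity as a Koszul Euler characteristic,
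\[
e(\boldsymbol f,\varpi;A')=\operatorname{rank}_{\OO}R_S(\bt)\,.
\]
If $R_S(\bt)$ is flat, the right side is the length of $A'/(\boldsymbol f,\varpi)$. Then $A'$ is Cohen--Macaulay by \cite[Theorem 17.11]{Matsumura}.
\end{proof}

Together with Theorem~\ref{th:even}, this gives the following.

\begin{theorem}\label{th:RT}
Let $p\ge5$, and let $\rhobar$ and $\bt$ be as in \ref{ch:global}. If $\rhobar|_{G_{\QQ_p}}$ satisfies Hypothesis~\ref{hy:smooth} and $\bt$ is even, then $R_S(\bt)\to\TT_S(\bt)$ is an isomorphism. \qed
\end{theorem}

\section{A counterexample in weight $p^2$}\label{se:odd}

We compare the Hecke algebra with and without the operator $T_p$. Patching the duals of spaces of cusp forms for this purpose is due to Emerton and Bao, and Bao identifies the difference modulo $p$ with the dual of the kernel of the theta operator; see \cite{Bao}. What we add is a computation modulo $p^2$.

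\begin{chunk}\label{ch:theta}
Fix $N\ge5$ prime to $p$. Let $S_j\subset\FF_p\pos q$ be the space of $q$-expansions of Katz cusp forms of weight $j$ on $\Gamma_1(N)$ over $\FF_p$. For $j\ge2$ these lift to the space $S_j(\ZZ_p)$ of cusp forms over $\ZZ_p$. One has $S_j\subseteq S_{j+p-1}$. For $f\ne0$, the integers $j$ with $f\in S_j$ are congruent modulo $p-1$, and the least of them is written $\fil f$. Set $\theta=q\,d/dq$ and $U(\sum a_nq^n)=\sum a_{pn}q^n$, so that
\begin{equation}\label{eq:U}
(Uf)^p=f-\theta^{p-1}f\,.
\end{equation}
We use the following facts from \cite{Katz} and \cite[\S4]{Gross}.
\begin{enumerate}[\quad\rm(1)]
\item A form in $S_j$ lies in $S_{j-p+1}$ if and only if it vanishes at the supersingular points. Moreover $\fil(f^p)=p\fil f$.
\item One has $\theta S_j\subseteq S_{j+p+1}$, and $\theta S_j\subseteq S_{j+2}$ when $p\mid j$.
\item If $p\nmid\fil f$, then $\fil(\theta f)=\fil f+p+1$.
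\item If $\theta f=0$, then $f$ is the $p$th power of a cusp form.
\end{enumerate}
\end{chunk}

\begin{lemma}\label{le:cycle}
For $f\in S_p$, one has $\theta f\in S_3$ if and only if $Uf\in S_1$.
\end{lemma}

\begin{proof}
In any case $\theta f\in S_{p+2}$. If $\theta f\notin S_3$, then $\fil(\theta^if)=1+i(p+1)$ for $1\le i\le p-1$. In particular $\fil(\theta^{p-1}f)=p^2$, and \eqref{eq:U} gives $\fil(Uf)=p$.

If $\theta f\in S_3$, then $\theta^{p-2}f\in S_{p^2-2p}$, and so $\theta^{p-1}f\in S_{p^2-2p+2}$. By \eqref{eq:U}, either $Uf=0$ or $\fil(Uf)$ is less than $p$ and congruent to $1$ modulo $p-1$.
\end{proof}

Let $\mathcal K_n$ be the group of forms in $S_{p^2}(\ZZ_p)/p^n$ that are power series in $q^p$.

\begin{proposition}\label{pr:p2}
The image of the reduction map $\mathcal K_2\to\mathcal K_1$ is
\[
\{f^p\mid f\in S_p\text{ and }Uf\in S_1\}\,.
\]
\end{proposition}

\begin{proof}
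By \ref{ch:theta}, $\mathcal K_1$ consists of the forms $f^p$ with $f\in S_p$. Fix such an $f$ and a lift $F\in S_p(\ZZ_p)$. Let $\delta\in\FF_p\pos q$ be the reduction of $(F(q)^p-F(q^p))/p$. Differentiating gives
\[
\theta\delta=\Phi,\quad\text{where}\quad\Phi=f^{p-1}\theta f-(\theta f)^p\,.
\]
The lifts of $f^p$ to $S_{p^2}(\ZZ_p)/p^2$ are the forms $F^p-ph=F(q^p)+p(\delta-h)$ with $h\in S_{p^2}$. Such a lift lies in $\mathcal K_2$ precisely when $\theta h=\Phi$. By Lemma~\ref{le:cycle}, we have to show that $\Phi\in\theta S_{p^2}$ if and only if $\theta f\in S_3$.

Suppose $\Phi\in\theta S_{p^2}$. Then $\Phi$ and $f^{p-1}\theta f$ both lie in $S_{p^2+2}$, so $(\theta f)^p$ does too. This rules out $\fil(\theta f)=p+2$, and hence $\theta f\in S_3$.

Suppose $\theta f\in S_3$. Then $\Phi\in S_{p^2+2}$, and we may assume $\Phi\ne0$. As $\theta^p=\theta$ on $\FF_p\pos q$, the cusp form $\theta^{p-2}\Phi$ solves $\theta h=\Phi$, and its weight is $1$ modulo $p-1$. Among all such solutions choose $h$ of least filtration $j$, and assume $j>p^2$. Then $p\mid j$ by \ref{ch:theta}(3), so $j=pi$ with $i\ge2p-1$.

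The sheaf of cusp forms of weight $i-p+1\ge3$ has no $\mathrm H^1$. So $S_i$ surjects onto the sections of weight $i$ over the supersingular locus. That locus is finite \'etale over $\FF_p$, so the $p$th power map on it is a bijection from sections of weight $i$ to sections of weight $j$. Thus there is $g\in S_i$ such that $h-g^p$ vanishes at the supersingular points. This is a solution of smaller filtration, a contradiction. Hence $h\in S_{p^2}$.
\end{proof}

\begin{chunk}\label{ch:duality}
Let $\TF$ be the $\ZZ_p$-algebra generated by all Hecke and diamond operators on $S_{p^2}(\ZZ_p)$. Let $\TT$ be the subalgebra generated by the diamond operators and the $T_n$ with $p\nmid n$, and set $W=\TF/\TT$. The pairing $(T,F)\mapsto a_1(TF)$ between $\TF$ and $S_{p^2}(\ZZ_p)$ is perfect. The group $\mathcal K_n$ is stable under $\TT$, since deleting the coefficients of index divisible by $p$ commutes with $\TT$. Hence $\mathcal K_n=\Hom(W,\ZZ/p^n)$, and the image of $\mathcal K_2\to\mathcal K_1$ is dual to $pW/p^2W$. The map $f\mapsto f^p=f(q^p)$ is $\TT$-linear, so Proposition~\ref{pr:p2} gives an isomorphism of $\TT$-modules
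\begin{equation}\label{eq:dual}
\Hom(pW/p^2W,\FF_p)\cong\{f\in S_p\mid Uf\in S_1\}\,.
\end{equation}
\end{chunk}

\begin{chunk}\label{ch:CM}
Choose a prime $\ell>3$ with $\ell\equiv3\pmod4$ and $\ell\not\equiv1\pmod p$, such that $p$ is inert in $L=\QQ(\sqrt{-\ell})$. This is possible since $p\ge5$. As $p-1$ is even, $L$ has an unramified Hecke character of infinity type $(p-1,0)$. Let $f_0$ be the associated newform. It has weight $p$ and level $\ell$, its character is the quadratic character $\chi_L$, and $a_p(f_0)=0$.

Let $\rhobar$ be the residual representation of $f_0$ and $\rbar$ its restriction to $G_{\QQ_p}$. On inertia $\rbar$ is $\omega_2^{p-1}\oplus\omega_2^{p(p-1)}$, where $\omega_2$ is a fundamental character of level two. So $\rbar$ is absolutely irreducible. The ratio of the two characters has order $(p+1)/2\ge3$, so $L$ is the only quadratic field from which $\rhobar$ is induced. It follows that $\rhobar$ satisfies the conditions in \ref{ch:global}.

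At $\ell$ the representation $\rhobar$ is an unramified twist of $1\oplus\chi_L$. Since $\ell\not\equiv1\pmod p$, one has $\mathrm H^2(G_{\QQ_\ell},\ad^0\rhobar)=0$, and every lift has the same restriction to inertia at $\ell$.

From now on $\OO$ is the ring of Witt vectors of $\FF$, and in weight $k$ we use the determinant $\chi_L\varepsilon^{k-1}$. The trace of the crystalline Frobenius is an element $a\in R(k)[1/p]$; see \cite[Theorem 2.5.5]{Kisin08}. At a modular point its value is the eigenvalue of $T_p$; see \cite{Scholl}. In weight $p$ one has
\begin{equation}\label{eq:weight-p}
R(p)=\OO\pos a\,;
\end{equation}
see \cite[\S2]{CEGGPS}. Set $R=R(p^2)$, and let $\fn$ be its maximal ideal.
\end{chunk}

\begin{chunk}\label{ch:TW}
Let $Q$ be a set of Taylor--Wiles primes for $\rhobar$, possibly empty, with a chosen eigenvalue of Frobenius at each. Take $N=\ell\prod_{v\in Q}v$, and let $\Delta_Q$ be the largest $p$-quotient of $(\ZZ/N)^\times$. These data determine a maximal ideal $\fm_Q$ of $\TT\otimes\OO$. Write $\TT_Q$, $\TF_Q$ and $W_Q$ for the localizations at $\fm_Q$ of the objects in \ref{ch:duality}, tensored with $\OO$.

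We recall the standard properties of these rings; see \cite[Chapters 2 and 4]{DDT} and \cite{Diamond}, and \cite[\S3]{Bao} for the present setting.
\begin{enumerate}[\quad\rm(1)]
\item $\TT_Q$ is reduced, and it contains the image of $\OO[\Delta_Q]$. It carries a deformation of $\rhobar$, which we twist by a character of $\Delta_Q$ to have determinant $\chi_L\varepsilon^{p^2-1}$. This makes $\TT_Q$ a quotient of $R_S(p^2)$ for $S=\{p,\ell,\infty\}\cup Q$, and in particular an $R$-algebra.
\item $\TF_Q$ is free over $\OO[\Delta_Q]$, and its quotient by the augmentation ideal is $\TF_\varnothing$. Freeness holds because $\TF_Q$ is dual to a summand of the cusp forms on an \'etale $\Delta_Q$-cover, and $\mathrm H^1$ vanishes in weight $p^2$.
\item There is an integer $g\ge1$ such that for each $n\ge1$ there is a set $Q_n$ of $g$ Taylor--Wiles primes, all congruent to $1$ modulo $p^n$, for which $\TT_{Q_n}$ is a quotient of the $R$-algebra $R_\infty=R\pos{x_1,\dots,x_{g-1}}$.
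\end{enumerate}
\end{chunk}

\begin{lemma}\label{le:W}
One has $pW_\varnothing\ne0$. There is an integer $e$ such that, for all $Q$,
\[
p^eW_Q=0\quad\text{and}\quad\fn\,pW_Q\subseteq p^2W_Q\,.
\]
\end{lemma}

\begin{proof}
Choose $m$ with $p^ma\in R$. As $\TT_Q$ is reduced, $T_p$ is the image of $a$ times a unit of $\TT_Q$, the unit coming from the twist. So $p^mT_p\in\TT_Q$. By \ref{ch:TW}(2) and the Cayley--Hamilton theorem, $\TF_Q$ is spanned over $\TT_Q$ by the $T_p^i$ with $i<d=\operatorname{rank}_\OO\TF_\varnothing$. Thus $p^{md}W_Q=0$.

The representation $\rhobar$ does not occur in weight one, by \cite[Theorem 4.5]{Edixhoven}. So \eqref{eq:dual} identifies the dual of $pW_Q/p^2W_Q$ with the kernel of $U=T_p$ on $(S_p\otimes\FF)_{\fm_Q}$. For $Q=\varnothing$ this kernel contains the reduction of $f_0$, whence $pW_\varnothing\ne0$.

The image of $\TT_Q$ in the endomorphisms of $(S_p\otimes\FF)_{\fm_Q}$ is also a quotient of the analogous Hecke algebra of weight $p$. The two deformations of $\rhobar$ over this image have the same traces, so they coincide. Hence the local deformation ring acts on this space through $R(p)/p$, with $a$ acting as $U$ times a unit. By \eqref{eq:weight-p}, the element $a$ generates the maximal ideal of $R(p)/p$. So $\fn$ annihilates the kernel of $U$, and therefore also $pW_Q/p^2W_Q$.
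\end{proof}

\begin{theorem}\label{th:odd}
Let $p\ge5$, and let $\rbar\colon G_{\QQ_p}\to\GL_2(\FF)$ restrict to $\omega_2^{p-1}\oplus\omega_2^{p(p-1)}$ on inertia. Let $\psi$ be a crystalline lift of $\det\rbar$ of weight $p^2-1$. Then $R(p^2)$ is nonzero and not Cohen--Macaulay.
\end{theorem}

\begin{proof}
After enlarging $\OO$, any two such pairs $(\rbar,\psi)$ differ by an unramified twist. So it is enough to treat the ring $R$ of \ref{ch:CM}. It is nonzero because it maps to $\TT_\varnothing\ne0$.

Set $S_\infty=\OO\pos{y_1,\dots,y_g}$, and choose surjections $S_\infty\to\OO[\Delta_{Q_n}]$ and $R_\infty\to\TT_{Q_n}$ as in \ref{ch:TW}(3). The usual diagonal argument produces a commutative ring $\TF_\infty$, finite and free over $S_\infty$, with maps of $R$-algebras $R_\infty\to\TF_\infty\twoheadrightarrow\TF_\varnothing$. Modulo each open ideal of $S_\infty$, these data are isomorphic to those of $\TF_{Q_n}$ for infinitely many $n$. The image $\TT_\infty$ of $R_\infty$ is closed, contains the image of $S_\infty$, and maps onto $\TT_\varnothing$. So Lemma~\ref{le:W} passes to the limit, and the finitely generated $R_\infty$-module $W_\infty=\TF_\infty/\TT_\infty$ satisfies
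\begin{equation}\label{eq:Winfty}
pW_\infty\ne0,\qquad p^eW_\infty=0,\qquad\fn\,pW_\infty\subseteq p^2W_\infty\,.
\end{equation}

We claim that $R_\infty\to\TT_\infty$ is bijective. The $R_\infty$-module $\TF_\infty$ has depth $g+1=\dim R_\infty$, so its support is a union of irreducible components. Let $\mathfrak q$ be a minimal prime of $R$, and set $S=\{p,\ell,\infty\}$. By \ref{ch:global}(1) the ring $R_S(p^2)/\mathfrak qR_S(p^2)$ has positive dimension, so by \ref{ch:global}(2) it has a $\overline\QQ_p$-point. By \ref{ch:global}(3) and \ref{ch:CM}, this point comes from a newform of weight $p^2$ and level $\ell$. It is thus a point of $\TT_\varnothing$, and lies in the support of $\TF_\infty$. As $R[1/p]$ is regular, the only component of $\Spec R_\infty$ through this point is the one defined by $\mathfrak q$. So the support is all of $\Spec R_\infty$. The claim follows, since $R_\infty$ is reduced.

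Suppose that $R$, and hence $R_\infty$, is Cohen--Macaulay. The exact sequence
\[
0\to R_\infty\to\TF_\infty\to W_\infty\to0
\]
shows that $\operatorname{depth}W_\infty\ge g$. Every nonzero submodule of $W_\infty$ then has dimension at least $g$; see \cite[Theorem 17.2]{Matsumura}. However, by \eqref{eq:Winfty} the submodule $pW_\infty$ is nonzero and annihilated by $\fn^e$. Its dimension is therefore at most $\dim R_\infty/\fn R_\infty=g-1$, a contradiction.
\end{proof}

By Proposition~\ref{pr:flat}, the failure is visible in every globalization.

\begin{corollary}
Let $\rhobar$ and $S$ be as in \ref{ch:global}, with $\rhobar|_{G_{\QQ_p}}$ and $\psi|_{G_{\QQ_p}}$ as in Theorem~\ref{th:odd}. The crystalline deformation ring $R_S(p^2)$ has nonzero $p$-torsion, and so $R_S(p^2)\to\TT_S(p^2)$ is not an isomorphism. \qed
\end{corollary}

\end{document}
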